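\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{$L^\infty$ instability of Prandtl layers without forcing,\\ at every time and every small viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}

Prandtl's Ansatz describes a slightly viscous flow near a wall as an Euler flow, plus a layer of width $\sqrt\nu$, plus a remainder which is small in $L^\infty$. Grenier and Nguyen showed that the remainder can be of order one at a time $T^\nu\to0$, when a perturbation and a force, both small and depending on $\nu$, are applied to an unstable shear layer. We prove that in the half plane no force is needed, that a single smooth perturbation serves all small viscosities, and that the remainder is of order one at every time of a fixed interval $(0,T_0]$. The Euler and Prandtl solutions are smooth and explicit.

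We also obtain a remainder of order one, again with no body force, for a flow which has no boundary layer initially and whose wall is smoothly set in motion. The nonlinear part of the proof shows that exponential linear growth implies an instability of order one, without any assumption on the spectrum.

\section{Introduction}

We consider the Navier Stokes equations, with no force, in the half plane $\RR\times\RR_+$ or in its periodic version $\TT\times\RR_+$, where $\TT=\RR/2\pi\ZZ$:
\begin{equation}\label{NS}
\partial_tu^\nu+u^\nu\cdot\nabla u^\nu-\nu\Delta u^\nu+\nabla p^\nu=0,\qquad \nabla\cdot u^\nu=0,\qquad u^\nu|_{y=0}=0 .
\end{equation}
The formal limit of $u^\nu$ is a solution $u^E$ of Euler equations, which slips along the wall. Prandtl's Ansatz is
\begin{equation}\label{Ansatz}
u^\nu=u^E(t,x,y)+u^P(t,x,y/\sqrt\nu)+\cR^\nu,\qquad \|\cR^\nu\|_{L^\infty}\to0 ,
\end{equation}
where $u_1=u_1^E(t,x,0)+u_1^P(t,x,Y)$ vanishes at $Y=0$, tends to $u_1^E(t,x,0)$ at infinity, and solves
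\begin{equation}\label{Prandtl}
\partial_tu_1+u_1\partial_xu_1+u_2\partial_Yu_1=\partial_Y^2u_1-\partial_xp^E(t,x,0),\qquad u_2=-\int_0^Y\partial_xu_1 .
\end{equation}

The Ansatz holds for a short time if the data are analytic \cite{SC}, if the vorticity vanishes near the wall \cite{Mae}, or if the data are analytic near the wall \cite{KNVW}. It also holds for Gevrey perturbations of concave shear layers \cite{GMM}. For symmetric flows driven by a moving wall, see \cite{LMNT}.

In the other direction, Grenier \cite{Gre} proved that perturbations of size $\nu^N$ of a Rayleigh unstable layer can grow to the size $\nu^{1/4}$. Beyond this size a sublayer of width $\nu^{3/4}$ spoils the energy estimate. Grenier and Nguyen \cite{GN} reached the size one, at a time $T^\nu=O(\sqrt\nu\log\nu^{-1})$, by allowing in addition a force of size $\nu^N$. Theirs is the theorem which we improve. Bian and Grenier \cite{BG} described secondary instabilities and treated more general layers, also with a force. The Navier boundary condition is studied in \cite{Pad,QR}. In these works the perturbation is chosen anew for each $\nu$, and the remainder is shown to be large at one instant, which tends to $0$. They do not exclude that \eqref{Ansatz} holds for each fixed perturbation, or at each fixed positive time.

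\subsection{Main results}

A \emph{shear layer} is a real solution, for $0\le t\le1$, of
\begin{equation}\label{heat}
\partial_tU=\partial_Y^2U+g'(t),\qquad U(t,0)=0,\qquad U(t,+\infty)=g(t),
\end{equation}
with $g$ smooth. Then $U^\nu=U(t,y/\sqrt\nu)e_1$ solves \eqref{NS} with pressure $-g'(t)x$. By the solution with perturbation $w$ we mean the solution of \eqref{NS} with $u^\nu(0)=U^\nu(0)+w$, for which $u^\nu-U^\nu$ is a mild solution in $L^2$, or in $L^p$ with $4\le p<\infty$. It exists on $[0,1]$ and is unique (see Section \ref{sec-half}).

A \emph{vortex field} is a sum $w=\sum_j\nabla^\perp\psi_j$, converging in every $C^s$, where the $\psi_j$ are smooth, are supported in disjoint closed discs contained in $\{y>0\}$, and are radial about the centers of these discs. Each term is a steady Euler flow whose pressure vanishes outside its disc. Hence
$$
u^E=g(t)e_1+w\Big(x-\int_0^tg,\,y\Big)
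$$
is a smooth solution of Euler equations, equal to $g(t)e_1$ on the wall. The corresponding solution of \eqref{Prandtl} is $U$ itself. The remainder in \eqref{Ansatz} is therefore
\begin{equation}\label{rem}
\cR^\nu=u^\nu-U^\nu-w\Big(x-\int_0^tg,\,y\Big).
\end{equation}

We call \emph{unstable profile} a real function $U_0$, smooth on $[0,\infty)$, with $U_0(0)=0$, such that $U_0'$ is holomorphic and exponentially decaying in a sector around $\RR_+$, and such that the Rayleigh equation
$$
(U_0-c)(\psi''-\alpha^2\psi)=U_0''\psi
$$
has a nonzero solution $\psi\in H^1_0(\RR_+)$ for some $\alpha>0$ and $\Im c>0$. The eigenvalue need not be simple. An explicit example follows Proposition \ref{prop-long}. In the first two theorems $g$ is constant, and $U$ is the solution of the heat equation starting from $U_0$.

\begin{theorem}\label{theo1}
Let $U_0$ be an unstable profile. There exist $\sigma>0$, $T_0>0$ and $p<\infty$ with the following property. For any $s$ and $\delta>0$ there are $\nu_0>0$ and a vortex field $w\in\bigcap_nW^{n,p}(\RR\times\RR_+)$, independent of $\nu$, with $\|w\|_{W^{s,p}}\le\delta$, such that the solutions of \eqref{NS} with perturbation $w$ satisfy
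$$
\|\cR^\nu(t)\|_{L^\infty}\ge\sigma\qquad\hbox{for all }0<\nu\le\nu_0\hbox{ and all }\nu^{1/20}\le t\le T_0 .
$$
\end{theorem}

Thus \eqref{Ansatz} holds at no time in $(0,T_0]$, and along no sequence of viscosities. The place where we find a large remainder depends on $\nu$ and $t$, and goes to infinity as $\nu\to0$. In the periodic case we show that, along a sequence of viscosities, the Ansatz fails near every point of the wall.

\begin{theorem}\label{theo2}
Let $U_0$ be an unstable profile. There exist $\sigma,C>0$ with the following property. For any $s$ and $\delta>0$ there are a compactly supported vortex field $w$ on $\TT\times[0,\infty)$, with $\|w\|_{C^s}\le\delta$, and a sequence $\nu_j\to0$, such that
$$
\sup_{|x-x_0|+y\le C\sqrt{\nu_j}}|\cR^{\nu_j}(\nu_j^{1/20},x,y)|\ge\sigma\qquad\hbox{for all $j$ and all }x_0\in\TT .
$$
\end{theorem}

The proof also gives the statement of \cite{GN} itself, for periodic perturbations, with a zero force (Remark \ref{rem-GN}). In these results the initial velocity still depends on $\nu$ through the initial layer. The last theorem removes this layer.

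\begin{theorem}\label{theo3}
There exist $\sigma,c>0$, $p<\infty$, sequences $\nu_j\to0$ and $t_j\in[0,1]$, and a function $g\in C^\infty([0,1])$, flat at $t=0$, such that the following holds for the shear layer \eqref{heat} with $U(0,\cdot)=0$.
\begin{itemize}
\item[(i)] On $\TT\times\RR_+$ there are vortex fields $w_j$, with $\|w_j\|_{C^s}\le C_se^{-c/\sqrt{\nu_j}}$ for all $s$, such that the solution with $u^{\nu_j}(0)=w_j$ satisfies $\|\cR^{\nu_j}(t_j)\|_{L^\infty}\ge\sigma$.
\item[(ii)] On $\RR\times\RR_+$ there is one vortex field $w\in\bigcap_nW^{n,p}$ such that the solutions with $u^\nu(0)=w$ satisfy $\|\cR^{\nu_j}(t_j)\|_{L^\infty}\ge\sigma$ for all $j$.
\end{itemize}
\end{theorem}

In the frame of the outer stream, Theorem \ref{theo3} describes a fluid at rest at infinity, with neither force nor imposed pressure gradient, above a wall which slides with velocity $-g(t)$. The layer becomes unstable only later, and there is no force to excite it at that moment. This difficulty is pointed out, for flows without boundary, in \cite{LZ}.

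We do not know how to obtain a remainder of order one from a fixed datum of finite energy when $g=0$ and there is no initial layer. Our results also say nothing on convergence in $L^2$.

\subsection*{Notations}

We set $\nabla^\perp=(\partial_y,-\partial_x)$ and $h=\sqrt\nu$. The parameter $h$ is always small enough, and the constants $C,c$ do not depend on it. A prime on a function of $Y$ denotes $\partial_Y$. For $\Re\alpha>0$ we define
$$
I_\alpha f(Y)=\int_0^Ye^{-\alpha(Y-Z)}f(Z)\,dZ,\qquad J_\alpha f(Y)=\int_Y^\infty e^{-\alpha(Z-Y)}f(Z)\,dZ .
$$
The \emph{quadratic mean} of $v$ on a set $D$ is $|D|^{-1/2}\|v\|_{L^2(D)}$.

\section{General strategy}

In the variables $(\tau,X,Y)=(t,x,y)/h$, the perturbation $v=u^\nu-U^\nu$ is divergence free, vanishes on the wall, and solves
\begin{equation}\label{pert}
\cL v+v\cdot\nabla v+\nabla\pi=0,\qquad \cL v=\partial_\tau v+U\partial_Xv+U'v_2e_1-h\Delta v,
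\end{equation}
with $U=U(h\tau,Y)$. For all our layers, $U'$ is continuous in $t$ with values in $L^\infty(\RR_+)$, is holomorphic in $Y$ in a sector, and satisfies for some $0<\theta_0\le\pi/8$
\begin{equation}\label{H}
|U'(t,Y)|\le C_0e^{-\theta_0|Y|},\qquad|\arg Y|<\theta_0,\quad0\le t\le1 .
\end{equation}
For the layer issued from an unstable profile, this is seen by writing $U'$ with the Neumann heat kernel and rotating the path of integration.

If $V$ is divergence free, vanishes on the wall and solves \eqref{pert} up to an error $E$, then
\begin{equation}\label{energy}
\frac d{d\tau}\|v-V\|_{L^2}\le(C_0+\|\nabla V\|_{L^\infty})\|v-V\|_{L^2}+\|E\|_{L^2}.
\end{equation}
When $V$ grows exponentially up to the size one, its sublayer produces a loss $e^{Ch^{-1/2}}$ in \eqref{energy}. We beat this loss by keeping about $h^{-2/3}$ terms in the expansion of \cite{Gre}. As in \cite{GN}, the terms are bounded through generator functions. Ours are truncated, so that they accept compactly supported data, and they obey a maximum principle.

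In this estimate the spectrum plays a role only for a bounded number of terms. We may even dispense with it entirely, by choosing the final time and the amplitude so that the largest of these terms has size one. This gives Theorem \ref{theo-soft}.

The instability is started by rows of very small radial vortices. At the viscosity for which they are designed, they diffuse into each other and form a growing wave. At much smaller viscosities they travel with the outer stream and are not felt by the wall.

Finally, in Theorem \ref{theo3} the wave has to survive a stable phase. For a complex wave number there is no such phase, and the wave can be followed. The two constants theorem then brings its growth back to a real wave number.

\section{Generator functions}

\subsection{Definition}

We fix an interval $[\alpha_-,\alpha_+]\subset(0,\infty)$ and set $\beta=\frac14\min(\alpha_-,\theta_0)$ and $r_0=\frac14\sin\theta_0$. Until Section \ref{sec-half}, all fields are $2\pi/\alpha$ periodic in $X$ for some $\alpha\in[\alpha_-,\alpha_+]$. We write $v=\sum_{\xi\in\alpha\ZZ}v_\xi e^{i\xi X}$, and $\|v\|_2$ is the $L^2$ norm over one period.

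Let $0<\rho\le1/8$, let $L\ge0$ be an integer, and let $c_l=(l+1)\rho^l/l!$. For a function $F(\lambda)$ defined near $\lambda=1$, we set $|F|_{\rho,L}^2=\sum_{l\le L}c_l^2|F^{(l)}(1)|^2$. The generator function of $f$ at the point $Y$ is this quantity for $F(\lambda)=f(\lambda Y)$:
$$
[f]_{\rho,L}(Y)=\Big(\sum_{l=0}^Lc_l^2Y^{2l}|f^{(l)}(Y)|^2\Big)^{1/2},\qquad\|f\|_{\rho,L}=\sup_{Y>0}e^{\beta Y}[f]_{\rho,L}(Y).
$$
We always work in the closed subspace where $e^{\beta Y}[f]\to0$ as $Y\to\infty$, uniformly in time if $f$ depends on time. We omit $\rho$ and $L$ when they do not change.

\subsection{Properties}

\begin{lemma}\label{lem-gen}
For $\rho<\rho'\le r_0/2$ and $|\xi|\ge\alpha_-$, with constants independent of $\rho,\rho',L,\xi$,
\begin{gather}
[f_1f_2]\le3[f_1][f_2],\qquad[Yf']_{\rho,L-1}\le\frac C{\rho'-\rho}[f]_{\rho',L},\label{g1}\\
[f]\le|f|+2\rho Y[f'],\qquad[f/Y]\le\sup_Y[f']\quad\hbox{if }f(0)=0,\label{g2}\\
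[U']\le Ce^{-\theta_0Y/2},\qquad|U(\lambda Y)-U(Y)|_{\rho,L}\le C\rho,\label{g3}\\
\|\xi I_{|\xi|}f\|_{\rho,L}+\|\xi J_{|\xi|}f\|_{\rho,L}\le C\|f\|_{\rho,L}.\label{g4}
\end{gather}
\end{lemma}

\begin{proof}
If $a_l$ are the Taylor coefficients of $F$ at $1$, then $|F|_{\rho,L}$ is the $\ell^2$ norm of $((l+1)\rho^la_l)_{l\le L}$, and the $\ell^1$ norm of $(\rho^la_l)_{l\le L}$ is at most $\pi|F|_{\rho,L}/\sqrt6$. Young's inequality gives $|F_1F_2|_{\rho,L}\le3|F_1|_{\rho,L}|F_2|_{\rho,L}$. The function $Yf'$ corresponds to $\lambda F'$, whose coefficients are $la_l+(l+1)a_{l+1}$. Since $l\rho^{l-1}\le\rho'^{\,l}/(\rho'-\rho)$, this gives \eqref{g1}. The bounds \eqref{g2} follow from $c_l\le2\rho c_{l-1}$ and from $f(Y)/Y=\int_0^1f'(sY)\,ds$.

If $F$ is holomorphic for $|\lambda-1|\le r_0$, Cauchy's estimates give $|F-F(1)|_{\rho,L}\le C\rho\sup|F|$. With \eqref{H} this proves \eqref{g3}. It also gives $|\lambda e^{-\lambda|\xi|s}|_{\rho,L}\le Ce^{-|\xi|s/2}$ for $s\ge0$. Now
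$$
(I_{|\xi|}f)(\lambda Y)=\int_0^Y\lambda e^{-\lambda|\xi|(Y-Z)}f(\lambda Z)\,dZ,
$$
so that $[I_{|\xi|}f]\le CI_{|\xi|/2}[f]$, and likewise for $J$. As $\beta\le|\xi|/4$, \eqref{g4} follows.
\end{proof}

\section{Orr Sommerfeld equations}

\subsection{Reduction to a heat equation}

Let $\cL v+\nabla\pi=f$, with $v$ divergence free and zero on the wall. For $\xi\ne0$ we write $v_\xi=(\psi',-i\xi\psi)$ and, following Ukai \cite{Ukai}, we introduce $\zeta=\psi'+|\xi|\psi$. Then $\zeta$ vanishes at $Y=0$, $\psi=I_{|\xi|}\zeta$, and $\|\zeta\|_{L^2}=\|v_\xi\|_{L^2}$. Define
$$
R_\alpha[U]=U+K,\qquad K=-(1-2\alpha J_\alpha)U'I_\alpha .
$$
Since $(\partial_Y-\alpha)J_\alpha=-1$, a direct computation gives
\begin{equation}\label{factor}
U(\psi''-\alpha^2\psi)-U''\psi=(\partial_Y-\alpha)R_\alpha(\psi'+\alpha\psi).
\end{equation}
Applying $-J_{|\xi|}$ to the vorticity equation, we obtain
\begin{equation}\label{zeta}
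\partial_\tau\zeta-h(\zeta''-\xi^2\zeta)+i\xi R_{|\xi|}\zeta=f_{\xi,1}-J_{|\xi|}(|\xi|f_{\xi,1}-i\xi f_{\xi,2}).
\end{equation}
For $\xi=0$ we have $v_0=(\zeta,0)$, and \eqref{zeta} holds without the terms containing $\xi$.

The operator $K$ is compact on $L^2$. Hence the non real spectrum of $R_\alpha$ consists of isolated eigenvalues, which by \eqref{factor} are those of the Rayleigh equation. If $U''$ is bounded, both $K$ and $K^*$ map $L^2$ to $H^1$.

\subsection{Generator functions}

Let $\gamma>0$ be fixed, let $0\le T\le1/h$, and set
$$
a(\tau)=e^{-\gamma(T-\tau)},\qquad\|f\|_{n,\rho,L}=\sup_{0\le\tau\le T}a(\tau)^{-n}\|f(\tau)\|_{\rho,L}.
$$

\begin{proposition}\label{prop-lin}
There are $\rho_0\in(0,r_0/2]$ and $C$ such that the following holds for $\rho\le\rho_0$, $L\ge0$ and $n\ge1$. Let $|\xi|\le n\alpha$ or $|\xi|\ge1/h$. Assume that $v_\xi$ is smooth for $\tau>0$, and that $v_\xi(0)$ is smooth, vanishes on the wall, and is $O(e^{-2\beta Y})$ with all its derivatives. Then
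\begin{multline}\label{lin}
(n+|\xi|)\|v_\xi\|_{n,\rho,L}+\sqrt h\,\sup_{\tau,Y}a^{-n}|v_\xi'|\le C\|f_\xi\|_{n,\rho,L}+C\sup_{\tau,Y}a^{-n}|v_{\xi,2}|\\
+Ca(0)^{-n}\big((n+|\xi|)\|v_\xi(0)\|_{\rho,L}+\|v_\xi'(0)\|_{L^\infty}\big).
\end{multline}
\end{proposition}

\begin{proof}
Write $\|\cdot\|$ for $\|\cdot\|_{n,\rho,L}$. By \eqref{g4}, $\|\zeta\|$ and $\|v_\xi\|$ are comparable. We write \eqref{zeta} as
$$
\partial_\tau\zeta-h(\zeta''-\xi^2\zeta)+i\xi U\zeta=G .
$$
Applying the first bound in \eqref{g2} to $\psi$, and using \eqref{g3} and \eqref{g4}, we get
\begin{equation}\label{G}
\|G\|\le C\|f_\xi\|+C\sup a^{-n}|v_{\xi,2}|+C\rho|\xi|\,\|\zeta\| .
\end{equation}

We first check the behavior of $[\zeta]$ at the ends. For $|\lambda-1|\le r_0$, the Dirichlet heat kernel at time $s$, evaluated at $(\lambda Y,\lambda Z)$, is bounded by $Cs^{-1/2}\min(1,YZ/s)e^{-(Y-Z)^2/Cs}$. By the argument used for \eqref{g4}, Duhamel's iteration for \eqref{zeta} converges in our norm. It also shows that $e^{\beta Y}[\zeta]$ is continuous, and tends to $0$ as $Y\to0$ and as $Y\to\infty$, uniformly on $[0,T]$.

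We now apply Bernstein's method to $P=[\zeta]^2$. For $z=\zeta^{(l)}$,
$$
2Y^{2l}\Re(z''\bar z)-(Y^{2l}|z|^2)''\le16l^2Y^{2l-2}|z|^2-Y^{2l}|z'|^2 .
$$
We multiply by $c_l^2$ and sum over $l\le L$. As $4lc_l\le c_{l-1}$ for $\rho\le1/8$, the right hand sides have a nonpositive sum. In the term $i\xi U(\lambda Y)\zeta(\lambda Y)$, the part $i\xi U(Y)\zeta(\lambda Y)$ does not contribute to $\partial_\tau P$, and the rest is controlled by \eqref{g3}. Therefore
$$
\partial_\tau P-hP''+2h\xi^2P\le C\rho|\xi|P+2[G]\sqrt P .
$$
Consider a point where $a^{-2n}e^{2\beta Y}P$ is maximal. If $\tau=0$ there, $\|\zeta\|$ is bounded by the data. Otherwise $\partial_\tau P\ge2n\gamma P$ and $P''\le4\beta^2P$ at this point, whence
$$
(n\gamma+h\xi^2-2h\beta^2-C\rho|\xi|)\|\zeta\|\le\|G\| .
$$
The assumption on $\xi$ gives $n\gamma+h\xi^2-2h\beta^2\ge c(n+|\xi|)$. For $\rho_0$ small, this and \eqref{G} bound the first term in \eqref{lin}.

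For the second term we use Duhamel's formula with the source $G-i\xi U\zeta$, and the bound $\|\partial_Ye^{hs\partial_Y^2}\|_{L^\infty\to L^\infty}\le C(hs)^{-1/2}$. This controls $\sqrt h\,\zeta'$, and $v_\xi'=(\zeta'-|\xi|v_{\xi,1},-i\xi v_{\xi,1})$.
\end{proof}

\subsection{Lyapunov forms}

We pass from Rayleigh to Orr Sommerfeld equations by means of the quadratic form attached to an exponential dichotomy \cite{DK}, modified near the wall. Here and below, norms of functions of $Y$ which carry no index are those of $L^2(\RR_+)$.

\begin{proposition}\label{prop-Q}
Let $R=U+K$, with $U$ a real function. Let $\kappa\ge2$ and $\kappa^{-1}\le\eta\le\kappa$. Assume that $\|U\|_{W^{1,\infty}}$, $\|K\|_{L^2\to H^1}$, $\|K^*\|_{L^2\to H^1}$ and $\sup_{\Im c=\eta}\|(R-c)^{-1}\|$ are at most $\kappa$. Then there is a self adjoint operator $Q$, with $\|Q\|\le\kappa^C$, such that $q(f)=\langle Qf,f\rangle$ satisfies, for $f\in H^2\cap H^1_0$,
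\begin{equation}\label{Q}
2\Re\langle-iRf,Qf\rangle\ge2\eta\,q(f)+\frac\eta2\|f\|^2,\qquad2\Re\langle f'',Qf\rangle\ge\|f'\|^2-\kappa^C\|f\|^2 .
\end{equation}
If $R$ has spectrum above the line $\Im c=\eta$, then $q$ takes positive values. If not, $q(f)\le-\kappa^{-C}\|f\|^2$. If $R,\eta,\kappa$ are $C^1$ functions of $t$, with $\|\dot R\|,|\dot\eta|,|\dot\kappa/\kappa|\le\kappa$, then $\|\dot Q\|\le\kappa^C$. The constant $C$ is universal.
\end{proposition}

\begin{proof}
Let $A=-iR-\eta$ and $\cG=(R-c)^{-1}$. Let $\Pi$ be the Riesz projector on the spectrum above the line, defined with a contour made of a segment of the line and an arc of the circle $|c|=4\kappa$. Set
$$
\langle Q_0f,f\rangle=2\eta\int_0^\infty\big(\|e^{-sA}\Pi f\|^2-\|e^{sA}(1-\Pi)f\|^2\big)\,ds .
$$
Then $2\Re\langle Af,Q_0f\rangle=2\eta(\|\Pi f\|^2+\|(1-\Pi)f\|^2)\ge\eta\|f\|^2$. Moreover $Q_0\ge\eta/\|A\|$ on the range of $\Pi$, and $Q_0\le-\eta/\|A\|$ on its kernel. With $\cG_0=(U-c)^{-1}$, Plancherel's formula gives
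$$
F:=Q_0+1=\frac\eta\pi\int_{\Im c=\eta}\big(\cG^*(\Pi+\Pi^*)\cG+\cG_0^*\cG_0-\cG^*\cG\big)\,dc .
$$
The operators $\cG-\cG_0=-\cG_0K\cG$ and $\cG^*-\cG_0^*=-\cG_0^*K^*\cG^*$ map $L^2$ to $H^1$, with norms at most $\kappa^C(1+|c|)^{-2}$. Since $\cG_0$ is holomorphic inside the contour, $\Pi$ and $\Pi^*$ map $L^2$ to $H^1$, with norms at most $\kappa^C$. Also $\cG_0^*$ and $\cG^*$ are bounded on $H^1$ by $\kappa^C(1+|c|)^{-1}$. Hence $\|F\|_{L^2\to H^1}\le\kappa^C$.

Let $\theta(Y)=\tanh(\kappa^{C'}Y)$ and $Q=\theta F\theta-1$. As $F$ is self adjoint and $H^1\subset L^\infty$, we have $\|Q-Q_0\|\le\kappa^{C-C'/2}$. For $C'$ large, the first inequality in \eqref{Q} and the assertions on the sign of $q$ follow from those for $Q_0$. The second inequality follows from an integration by parts, because $\theta F\theta$ maps $L^2$ to $H^1_0$ with a norm polynomial in $\kappa$. The bound on $\dot Q$ is obtained by differentiating $\theta$ and the resolvents in the formulas for $\Pi$ and $F$.
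\end{proof}

\section{Construction of the instability}

\subsection{Iterative construction}

Let $N=\lceil h^{-2/3}\rceil$. We call \emph{seed} a real, smooth, divergence free field $\phi$ with the following properties. It vanishes on the wall and is $O(e^{-2\beta Y})$ with all its derivatives. Its frequencies lie in $\alpha(\pm1+M\ZZ)$ for some integer $M\ge h^{-2}$. Finally,
\begin{equation}\label{seed}
\sum_\xi\Big((1+|\xi|)\|\phi_\xi\|_{1/8,N}+\|\phi_\xi'\|_{L^\infty}\Big)\le1 .
\end{equation}
We define divergence free fields $v^1,\dots,v^N$, vanishing on the wall, by
$$
\cL v^n+\nabla\pi^n=f^n:=-\sum_{j+m=n}v^j\cdot\nabla v^m,\qquad v^1(0)=\phi,\qquad v^n(0)=0\ \ (n\ge2).
$$
They are smooth for $\tau>0$. The frequencies of $v^n$ lie in $\alpha([-n,n]+M\ZZ)$, so that Proposition \ref{prop-lin} applies to all of them.

Let $V=\sum_{n\le N}\epsilon^nv^n$, and let $E$ be its error in \eqref{pert}. We say that $\epsilon\phi$ \emph{bursts at time} $T$ if, on $[0,T]$,
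\begin{equation}\label{burst}
e^{\beta Y}\big(|V|+|\partial_XV|+Y|\partial_YV|\big)+\sqrt h\,|\nabla V|\le a,\qquad|E|\le e^{-N}a^Ne^{-\beta Y},
\end{equation}
and if the quadratic mean of $V(T)$ on one period of $\{0<Y<H_0\}$ is at least $5\sigma$. Here $\gamma,\sigma,H_0$ are positive constants, independent of $h$, $\phi$ and $T$.

In this case $\int_0^Te^{C_0(T-\tau)}a^Nd\tau\le1$ and $\int_0^T\|\nabla V\|_{L^\infty}d\tau\le Ch^{-1/2}$. By \eqref{energy}, the exact periodic solution $v$ with datum $\epsilon\phi$ satisfies
\begin{equation}\label{close}
\|v(T)-V(T)\|_2\le Ce^{Ch^{-1/2}-N}=O(h^\infty).
\end{equation}

\subsection{Bounds on $v^n$}

\begin{proposition}\label{prop-series}
Let $\gamma>0$. There is an integer $n_0$, and for each $B\ge1$ a constant $C_*\ge1$, with the following property. Let $\phi$ be a seed, $T\le1/h$ and $0<\eps\le e^{-\gamma T}$. Consider the bound
\begin{equation}\label{low}
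\eps^n\|v^n_\xi(\tau)\|\le Ba(\tau)^n,\qquad0\le\tau\le T,\quad|\xi|\le n\alpha .
\end{equation}
Assume one of the following:
\begin{itemize}
\item[(a)] \eqref{low} holds for all $n\le n_0$;
\item[(b)] \eqref{low} holds for $n=1$, and for $|\xi|\le n_0\alpha$ and $s\le\tau\le T$ the linearized evolution of the mode $\xi$ from $s$ to $\tau$ has norm at most $Be^{3\gamma(\tau-s)/2}$ in $L^2$.
\end{itemize}
Then, for $n\le N$ and $\tau\le T$,
\begin{equation}\label{vn}
\eps^n\Big(e^{\beta Y}\big(|v^n|+|\partial_Xv^n|+Y|\partial_Yv^n|\big)+\sqrt h\,|\nabla v^n|\Big)\le(C_*a)^n ,
\end{equation}
and \eqref{burst} holds for $\epsilon=s\eps$ whenever $0<s\le1/(8C_*)$.
\end{proposition}

\begin{proof}
We use $N+1-n$ derivatives for $v^n$, and set
$$
d_n(\rho)=\eps^n\sum_\xi(n+|\xi|)\|v^n_\xi\|_{n,\rho,N+1-n},\qquad D_n=\sup_{\rho<\rho_0}(\rho_0-\rho)^{n-1}d_n(\rho).
$$
We write $v^j\cdot\nabla v^m=v^j_1\partial_Xv^m+(v^j_2/Y)\,Y\partial_Yv^m$. Using \eqref{g1}, \eqref{g2} and $\partial_Yv_2^j=-\partial_Xv_1^j$, and choosing $\rho'=\rho+(\rho_0-\rho)/(m+1)$, we get
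\begin{align*}
\eps^n\sum_\xi\|f^n_\xi\|_{n,\rho,N+1-n}&\le C\sum_{j+m=n}d_j(\rho)\Big(d_m(\rho)+\frac{d_m(\rho')}{m(\rho'-\rho)}\Big)\\
&\le\frac C{(\rho_0-\rho)^{n-1}}\sum_{j+m=n}D_jD_m .
\end{align*}
Let $n_0\ge2C$, where $C$ is the constant in \eqref{lin}. If $n+|\xi|\ge n_0$, the term of \eqref{lin} containing $v_{\xi,2}$ is absorbed by the left hand side. For the remaining pairs we have $n\le n_0$ and $|\xi|\le n\alpha$, and we use $|v^n_{\xi,2}|^2\le2|\xi|\,\|v^n_\xi\|^2$. The last norm is bounded by \eqref{low}. In case (b) with $n\ge2$, Duhamel's formula bounds it instead by $CBa^n\|f_\xi^n\|_{n,\rho,0}$. The initial data contribute only for $n=1$, and by at most $C$, because $\eps\le a(0)$. Thus
$$
D_n\le CB\,\mathbf 1_{n\le n_0}+CB\sum_{j+m=n}D_jD_m .
$$
The equation $D=CB(z+\dots+z^{n_0})+CBD^2$ has a solution $D(z)$ which is holomorphic near $0$ and vanishes at $0$. Its coefficients dominate the $D_n$, which therefore grow at most geometrically. Taking $\rho=\rho_0/2$, and using also the second term of \eqref{lin}, we obtain \eqref{vn}.

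For $s\le1/(8C_*)$, summing \eqref{vn} gives the first bound in \eqref{burst}. The error $E$ is the sum of the terms $\epsilon^{j+m}v^j\cdot\nabla v^m$ with $j,m\le N<j+m$. Each is bounded by $2(a/8)^{j+m}e^{-\beta Y}$, which gives the second bound.
\end{proof}

Since $|V|\le e^{-\beta Y}$, to prove that $\epsilon\phi$ bursts it only remains to bound $\|V(T)\|_2$ from below by a constant. The next theorem does so for any layer satisfying \eqref{H}.

\begin{theorem}\label{theo-soft}
Let $\gamma>0$. Let $\phi$ be a seed such that $\|v^1(\tau_1)\|_2\ge\Gamma e^{\gamma\tau_1}$ for some $\tau_1\le1/h$ and $\Gamma\ge1$. Then $\epsilon\phi$ bursts at time $T$, for some $T\le\tau_1$ and $0<\epsilon\le1/\Gamma$.
\end{theorem}

\begin{proof}
Let $A$ be the ma\-xi\-mum of $e^{-\gamma\tau}\|v^n(\tau)\|_2^{1/n}$ over $n\le n_0$ and $0\le\tau\le\tau_1$. It is attained at some $(n_*,T)$, and $A\ge\Gamma$. With $\eps=e^{-\gamma T}/A$, assumption (a) holds with $B$ depending only on $\alpha_+$. The fields $V_n=\eps^nv^n(T)$ thus satisfy $\|V_n\|_2\le CC_*^n$ and $\|V_{n_*}\|_2=1$.

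The polynomial $\sum_{n=1}^{n_0}s^n\langle V_n,V_{n_*}\rangle$ has a coefficient equal to $1$. As norms are equivalent on polynomials of degree at most $n_0$, for any $s_0\le1$ there is $s\in(0,s_0]$ at which its modulus is at least $cs_0^{n_0}$. For $s_0\le1/(8C_*)$ and $\epsilon=s\eps$ we get
$$
\|V(T)\|_2\ge cs_0^{n_0}-C(C_*s_0)^{n_0+1}.
$$
We conclude by fixing $s_0$ small enough.
\end{proof}

\subsection{Rows of vortices}

Let $k$ be a large integer and $\alpha=kh$, so that our fields are $2\pi/k$ periodic in $x$. Let $M=\lceil e^{k^{1/10}}\rceil$ and $\frac12M^{-2}\le r\le M^{-2}$. Fix a radial function $\chi\ge0$ of Gevrey class $2$, supported in the unit disc, with integral $1$. Let $X_j=2\pi j/(\alpha M)$ for $j\in\ZZ$, and $Y_l=3rl$ for $l\ge1$. Given complex numbers $A_l$, with $|A_l|\le1$ and $A_l=0$ for $Y_l>2k^{1/10}$, we define the vortex field
\begin{equation}\label{rows}
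\phi=e^{-k^{4/5}}\sum_{j,l}\Re\big(A_le^{2\pi ij/M}\big)\,(\nabla^\perp\chi)\Big(\frac{X-X_j}r,\frac{Y-Y_l}r\Big).
\end{equation}
Summing over $j$ modulo $M$, we see that its frequencies lie in $\alpha(\pm1+M\ZZ)$. Using three derivatives in $X$ to sum over $\xi$, we bound the left hand side of \eqref{seed} by
$$
e^{-k^{4/5}+Ck^{1/10}}\big(CN^2k^{1/10}/r\big)^{N+4}\le\exp\big(-k^{4/5}+Ck^{23/30}\big).
$$
Hence $\phi$ is a seed. In the original variables it is supported in $\{y\le Ck^{-9/10}\}$, and it tends to $0$ in every $C^s$ as $k\to\infty$.

The stream function of its mode $\xi=\alpha$ is $e^{-k^{4/5}}\frac{\alpha Mr^2}{12\pi}\psi_r$, where
\begin{equation}\label{psir}
\psi_r(Y)=\frac3r\sum_lA_l\int_\RR\chi\Big(\frac Xr,\frac{Y-Y_l}r\Big)e^{-i\alpha X}dX .
\end{equation}
The prefactor of $\psi_r$ is at least $e^{-2k^{4/5}}$. For H\"older functions $\varphi$, and for $\alpha$ in a bounded subset of $\mathbb C$,
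\begin{equation}\label{Riemann}
\int\psi_r\varphi\,dY=3r\sum_lA_l\Big(\varphi(Y_l)+O\big(r^{1/4}\|\varphi\|_{C^{1/4}}\big)\Big).
\end{equation}

In the time $t=h\tau$, the mode $\xi=\alpha$ of $v^1$ solves
\begin{equation}\label{mode}
\partial_t\zeta=\zeta''-\alpha^2\zeta-ikR_\alpha[U(t)]\zeta,\qquad\zeta|_{Y=0}=0 .
\end{equation}
We shall also use the transposed equation
\begin{equation}\label{adj}
-\partial_tf=f''-ikR_\alpha^{\top}f,\qquad f|_{Y=0}=0,\qquad R_\alpha^\top=U-J_\alpha U'(1-2\alpha I_\alpha).
\end{equation}
The quantity $e^{\alpha^2t}\int\zeta f\,dY$ does not depend on $t$. The heat semigroup maps $L^2$ to $H^{7/4}$ with norm $Ct^{-7/8}$ for $t\le1$, and $H^{3/4}\subset C^{1/4}$. Hence a solution of \eqref{adj} on $[0,t_1]$ satisfies
\begin{equation}\label{smooth}
\|\alpha f(0)-f'(0)\|_{C^{1/4}}\le C(t_1^{-1}+k)\sup_{t\le t_1}\|f(t)\| ,
\end{equation}
where $f(0)$ is the value at $t=0$.

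\subsection{From periodic flows to the half plane}\label{sec-half}

We begin with the Cauchy problem at fixed $\nu$. The Stokes semigroup of the half plane satisfies the estimates of \cite{Ukai},
$$
\|e^{-tA}\mathbb P\,\nabla\cdot F\|_{L^{p}}\le Ct^{-1/2-1/p_1+1/p}\|F\|_{L^{p_1}},\qquad1<p_1\le p<\infty .
$$
As $U^\nu$ is bounded, the usual fixed point argument gives, for $p\ge4$, a unique local solution $u^\nu-U^\nu=\cS_\nu(t)w$ in $L^p$, continuous with respect to $w$. If it blows up at $t_*$, its norm is at least $c(t_*-t)^{1/p-1/2}$ near $t_*$.

Blow up is excluded by the splitting of \cite{Cal}. Write $w$ as a compactly supported field plus a field which is small in $L^p$. The second one gives a solution on $[0,1]$. The difference between $\cS_\nu(t)w$ and this solution obeys the energy estimate. It thus lies in $L^\infty_tL^2\cap L^2_tH^1\subset L^{2p/(p-2)}_tL^p$, which contradicts the blow up rate.

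\begin{lemma}\label{lem-train}
Let $\phi$ be given by \eqref{rows}, and assume that $\epsilon\phi$ bursts at time $T$. Let $\ell\ge e^{(4C_0+4)(T+N)}$, and let $\phi^\ell$ be the sum \eqref{rows} restricted to $|X_j|\le\ell$. Let $v$ be the solution of \eqref{pert} in the half plane with datum $\epsilon\phi^\ell$. Then the quadratic mean of $v(T)$ on $[-\ell,\ell]\times[0,H_0]$ is at least $4\sigma$.
\end{lemma}

\begin{proof}
Write $V=\nabla^\perp\Psi$ with $\Psi=0$ on the wall, so that $|\Psi|\le Ca$. By \eqref{burst}, $\partial_\tau V-h\Delta V+\nabla\pi=F$ with $|F|\le Ce^{-\beta Y}$. Maximal $L^2$ regularity for the Stokes system bounds $\partial_\tau V$ and $\nabla\pi$ by $Ch^{-1/2}$ in $L^2(0,T;L^2)$ over one period. The same bound follows for the nonzero modes of $\pi$ and $\partial_\tau\Psi$. The zero modes are
$$
\pi_0=-\int_Y^\infty F_{0,2}=O(e^{-\beta Y}),\qquad\partial_\tau\Psi_0=h\big[\partial_YV_{0,1}\big]_0^Y+\int_0^YF_{0,1}=O(1).
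$$

Let $\Theta=\theta(|X|-\ell)\,\theta(Y/\sqrt\ell)$, where $\theta$ is smooth, equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. The field $\tilde V=\nabla^\perp(\Theta\Psi)$ vanishes on the wall, and $|\nabla\tilde V|\le Cah^{-1/2}$. With the pressure $\Theta\pi$, it solves \eqref{pert} up to $\Theta E+\tilde E$, where $\tilde E$ is supported in the region where $\Theta$ varies.

On the two sides of this region, of area $O(\ell^{1/2})$, we have $|\tilde E|\le C(h^{-1/2}+|\pi|+|\partial_\tau\Psi|)$. On its top, of area $O(\ell^{3/2})$, we have $|\tilde E|\le C\ell^{-1/2}(1+|\pi|+|\partial_\tau\Psi|)$. Hence $\|\tilde E\|_{L^1(0,T;L^2)}\le Ch^{-2}\ell^{1/4}$. The difference $v(0)-\tilde V(0)$ is bounded and is supported in the strips $\big||X|-\ell\big|\le2$, $Y\le\sqrt\ell$. By \eqref{energy},
$$
\|v(T)-\tilde V(T)\|_{L^2}\le Ce^{Ch^{-1/2}}\big(\ell^{1/2}e^{-N}+h^{-2}e^{C_0T}\ell^{1/4}\big)=O(h^\infty)\,\ell^{1/2}.\qedhere
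$$
\end{proof}

We next place many such finite rows far from each other, a device familiar from ill posedness proofs such as \cite{BL}.

\begin{lemma}\label{lem-glue}
Let $w_j$ be finite vortex fields, with $\sum_j\|w_j\|_{W^{s,p}}<\infty$ for every $s$. Let $\Sigma_j$ be sets of pairs $(\nu,t)\in(0,1]\times[0,1]$. Assume that for each $(\nu,t)\in\Sigma_j$, the quadratic mean of $\cS_\nu(t)w_j$ on some rectangle is at least $4\sigma$. Assume also that, for fixed $j$, these rectangles stay in a bounded set, and that their areas and the viscosities are bounded below. Then there are $x_j\in\RR$ such that $w=\sum_jw_j(\cdot-x_je_1)$ is a vortex field and $\|\cS_\nu(t)w\|_{L^\infty}\ge2\sigma$ for all $(\nu,t)\in\bigcup_j\Sigma_j$.
\end{lemma}

\begin{proof}
Let $v$ and $\tilde v$ be two perturbations of finite energy solving the equations, and let $\tilde v_x$ be the translate of $\tilde v$ by $xe_1$. For $d=\cS_\nu(t)(v(0)+\tilde v_x(0))-v-\tilde v_x$, Ladyzhenskaya's inequality gives
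$$
\frac d{dt}\|d\|_{L^2}^2\le C_\nu\big(1+\|v\|_{L^4}^4+\|\tilde v\|_{L^4}^4\big)\|d\|_{L^2}^2+C_\nu\|v\otimes\tilde v_x\|_{L^2}^2 .
$$
For given data, and $\nu$ in a compact subset of $(0,1]$, the solutions form a compact subset of $C_tL^2\cap L^4_{t,x,y}$. Hence $d\to0$ in $C_tL^2$ as $x\to\infty$, uniformly in $\nu$. For the same reason, the $L^2$ norms of $v$ and $\tilde v$ outside a large disc are uniformly small.

We can therefore choose the $x_j$ one after the other, so large that the supports are disjoint and that the following holds. For $(\nu,t)\in\Sigma_j$, the first $j-1$ fields change the quadratic mean on the translated rectangle by less than $\sigma$. For $(\nu,t)\in\Sigma_n$ with $n<j$, adding the $j$th field changes the corresponding quadratic mean by less than $2^{-j}\sigma$. We pass to the limit using the continuity of $\cS_\nu(t)$ in $L^p$.
\end{proof}

\subsection{End of proof}

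Let $U_0$ be an unstable profile, and let $\Lambda>0$ be the supremum of $\xi\Im c$ over $\xi>0$ and over the eigenvalues $c$ of $R_\xi[U_0]$. It is finite, since $\xi\|K\|\le3C_0$. Choose $\alpha_0$ for which some eigenvalue satisfies $\alpha_0\Im c>3\Lambda/4$. Choose $\gamma\in(2\Lambda/3,3\Lambda/4)$ such that the line $\alpha_0\Im c=\gamma$ avoids the spectrum of $R_{\alpha_0}[U_0]$. We take $[\alpha_-,\alpha_+]=[\alpha_0/2,2\alpha_0]$, and for each $h$ we set
$$
k=\lceil\alpha_0/h\rceil,\qquad\alpha=kh=\alpha_0+O(h).
$$

\begin{proposition}\label{prop-all}
There are $T_0\in(0,1]$ and seeds $\phi_k$ of the form \eqref{rows}, which in the original variables depend only on $k$, with the following property. For every small $h$ and every $T\in[h^{-9/10},T_0/h]$, there is an integer $m\ge\gamma T$ such that $e^{-m}\phi_k$ bursts at time $T$.
\end{proposition}

\begin{proof}
Let $q$ be given by Proposition \ref{prop-Q} for $R_{\alpha_0}[U_0]$ and $\eta=\gamma/\alpha_0$. The operator $R_\alpha[U(t)]$ is norm continuous in $(\alpha,t)$. Hence, if $T_0$ and $h$ are small, \eqref{Q} shows that the solutions of \eqref{mode} satisfy
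\begin{equation}\label{cone}
\frac d{d\tau}q(\zeta)\ge2\gamma q(\zeta)+c\|\zeta\|^2,\qquad0\le\tau\le T_0/h .
\end{equation}
We argue in the same way for $R_{j\alpha_0}[U_0]$, $1\le j\le n_0$, with $\eta=3\gamma/(2j\alpha_0)$. As $3\gamma/2>\Lambda$, the corresponding forms are negative definite. This gives the bound on the linearized evolution required in assumption (b) of Proposition \ref{prop-series}. The negative modes follow by conjugation, and the zero mode solves the heat equation.

Integrating \eqref{cone} bounds $\int_0^Te^{-2\gamma\tau}\|\zeta\|^2d\tau$ in terms of the values at $0$ and $T$. Since also $\frac d{d\tau}\|\zeta\|^2\le C\|\zeta\|^2$, we find
\begin{equation}\label{convex}
\sup_{\tau\le T}e^{-\gamma\tau}\|\zeta(\tau)\|\le C\big(e^{-\gamma T}\|\zeta(T)\|+\|\zeta(0)\|\big).
\end{equation}

The map $\psi\mapsto\psi'+\alpha_0\psi$ is an isomorphism from $H^1_0$ to $L^2$. There is thus $\psi_0\in C_c^\infty(0,\infty)$, with $|\psi_0|\le1$, such that $\zeta_0=\psi_0'+\alpha_0\psi_0$ satisfies $q(\zeta_0)>0$. We define $\phi_k$ by \eqref{rows}, with $r=\alpha_0/(\alpha M^2)$ and $A_l=\psi_0(3l/M^2)$. The numbers $hr$, $hX_j$, $hY_l$ and $A_l$ depend only on $k$.

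Let $\zeta$ solve \eqref{mode} with datum $\psi_r'+\alpha\psi_r$. Let $\tilde\zeta$ be the solution obtained by replacing $\psi_r$ with $\psi_0(\alpha Y/\alpha_0)$, whose value at $Y_l$ is $A_l$. We pair $\zeta-\tilde\zeta$ with the solutions of \eqref{adj} on $[0,k^{-2}]$, and use \eqref{Riemann} and \eqref{smooth}. This gives $\|\zeta-\tilde\zeta\|\le Ck^2r^{1/4}$ at $t=k^{-2}$. At this time $\tilde\zeta$ tends to $\zeta_0$ in $L^2$ as $h\to0$, and hence $q(\zeta)\ge q(\zeta_0)/2$. By \eqref{cone}, $\|\zeta(T)\|\ge ce^{\gamma'T}$ for some fixed $\gamma'>\gamma$. As $T\ge h^{-9/10}$,
$$
\|v^1(T)\|_2\ge ce^{\gamma'T-2k^{4/5}}\ge e^{\gamma T}.
$$

Let $\eps=1/\|v^1(T)\|_2\le e^{-\gamma T}$. By \eqref{convex} and \eqref{seed}, the bound \eqref{low} holds for $n=1$. Proposition \ref{prop-series}(b) gives, for $\epsilon=s\eps$ and $s$ below some constant $s_0\le1/(8C_*)$,
$$
\|V(T)\|_2\ge s-C(C_*s)^2\ge s/2 .
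$$
We choose $s\in[s_0/e,s_0]$ such that $s\eps=e^{-m}$ with $m$ an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
In Proposition \ref{prop-all} we have $m\ge ck^{9/10}$ and $T+N\le Cm$. Lemma \ref{lem-train} therefore applies with a length $\ell$ given by $h\ell=e^{C_1m}$, for some constant $C_1\ge2$. For $k\ge k_0$ and $m\ge ck^{9/10}$, let $w_{k,m}$ be the sum of those vortices of $e^{-m}\phi_k$ whose centers satisfy $|x|\le e^{C_1m}$. This field does not depend on $\nu$. With $p=2C_1$, we have $\|w_{k,m}\|_{W^{s,p}}\le C_se^{-m/2}$. The sum of these norms is finite for every $s$, and tends to $0$ as $k_0\to\infty$.

Every pair $(\nu,t)$ with $\nu$ small and $h^{1/10}\le t\le T_0$ is assigned an index $(k,m)$ by Proposition \ref{prop-all}, applied with $T=t/h$. Lemmas \ref{lem-train} and \ref{lem-glue} give a vortex field $w$ such that $\|u^\nu(t)-U^\nu(t)\|_{L^\infty}\ge2\sigma$ for all these pairs. For $k_0$ large, $\|w\|_{W^{s,p}}\le\delta$ and $\|w\|_{L^\infty}\le\sigma$. We conclude by \eqref{rem}.
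\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
We construct $w=\sum_jw_j$ by induction. Let $W=\sum_{n<j}w_n$ be already chosen. It consists of finitely many vortices $\nabla^\perp\psi_l$. Take radial cut off functions $\chi_l$, equal to $1$ near the corresponding discs, whose supports are disjoint discs away from the wall. Using the heat semigroup of the plane, set
$$
W^\nu(t)=\sum_l\nabla^\perp\big(\chi_l\,e^{\nu t\Delta}\psi_l\big)(x-gt,y).
$$
The terms are radial and have disjoint supports, so that $W^\nu\cdot\nabla W^\nu$ is a gradient. Hence $ge_1+W^\nu$ solves the Navier Stokes equations in $\{y>0\}$ up to $O(e^{-c_j/\nu})$. It is Lipschitz uniformly in $\nu$, and $W^\nu$ vanishes for $y\le c_j$.

Let $k$ be large, $h=\alpha_0/k$ and $T=h^{-9/10}$. Let $w_j=e^{-m}\phi_k$ and $V$ be given by Proposition \ref{prop-all}. The new vortices lie below the previous ones. On the support of $W^\nu$, the functions $U-g$, $U'$, $V$ and $\nabla V$ are $O(e^{-c_j'/h})$. Thus $V+W^\nu$ solves \eqref{pert} up to $E$ plus a term of this size. Since $T\ll1/h$, \eqref{energy} shows as in \eqref{close} that the solution with perturbation $W+w_j$ differs from $U^\nu+V+W^\nu$ by $O(h^\infty)$ in $L^2(\TT\times\RR_+)$ at time $t=hT=\nu^{1/20}$.

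We fix $k$ so large that the quadratic mean of $u^\nu-U^\nu$ is at least $4\sigma$ on each period of $\{0<y<H_0h\}$, and we set $\nu_j=h^2$. We also require that $\|w_j\|_{C^{s+j}}\le2^{-j}\min(\delta,\sigma)$. Finally we require that adding $w_j$ changes the quadratic means at the viscosities $\nu_1,\dots,\nu_{j-1}$ by less than $2^{-j}\sigma$. This is possible because, at fixed viscosity, the solution depends continuously on its datum in $L^2$. The same continuity allows us to pass to the limit $j\to\infty$.
\end{proof}

\begin{remark}\label{rem-GN}
By density, we may also take $\psi_0=Y^2P(Y)e^{-\alpha_0Y}$ with $P$ a polynomial. A small fixed multiple of $\Re\nabla^\perp(\psi_0e^{i\alpha X})$ is then a seed, and the proof of Proposition \ref{prop-all} applies to all $T\in[C,T_0/h]$. Taking for $T$ a large multiple of $\log\nu^{-1}$ and using \eqref{close}, we obtain solutions of \eqref{NS} on $\TT\times\RR_+$ which start within any given power of $\nu$ of $U^\nu$ in $H^s$, and reach a distance $\sigma$ in $L^\infty$ at a time $O(\sqrt\nu\log\nu^{-1})$.
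\end{remark}

\section{Time dependent outer flow}

\subsection{The layer}

Let $\Phi(z)=\int_0^\infty b^{-1/2}e^{-(z+b)^2/4}\,db$. For $y_0\in(0,1]$, to be chosen later, we set
$$
g(t)=t^{-1/4}\Phi\Big(\frac{y_0}{\sqrt t}\Big),\qquad U(t,Y)=g(t)-t^{-1/4}\Phi\Big(\frac{Y+y_0}{\sqrt t}\Big).
$$
The last term is a superposition of heat kernels centered in $Y\le-y_0$. Hence $U$ is smooth, is flat at $t=0$, and satisfies \eqref{heat} and \eqref{H}. On $[0,\infty)$ we have $\Phi>0$ and $\Phi'<0$. The heat equation gives $\Phi''(0)=-\Phi(0)/4<0$. As $z\to\infty$,
$$
\Phi^{(n)}(z)\sim\sqrt{2\pi}\,(-z/2)^nz^{-1/2}e^{-z^2/4}.
$$

Let $z=y_0/\sqrt t$, and let $\delta(t)=\sqrt t/(1+z)$ be the thickness of the layer. In this section $y$ denotes $Y/\delta$. Then $U(t,\delta y)=g(t)U_z(y)$, where
$$
U_z=1-S_z,\qquad S_z(y)=\Phi\Big(z+\frac y{1+z}\Big)\Big/\Phi(z).
$$
With $\varpi=1+y/(1+z)^2$, we have uniformly in $z\ge0$
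\begin{equation}\label{Sz}
U_z'\ge c\varpi S_z,\qquad|S_z^{(n)}|\le C\varpi^nS_z\quad(n\le3).
\end{equation}
In particular $S_z$ decays exponentially and $U_z'(0)$ is bounded above and below. Moreover there is $z_0>0$ such that $U_z''(0)\ge c$ for $z\le z_0$. By dilation, $R_\alpha[U(t)]$ is unitarily equivalent to $g(t)R_{\alpha\delta}[U_z]$.

\subsection{Long waves}

The next statement is a uniform version, for complex wave numbers, of Tollmien's long wave expansion (see \cite{DR}).

\begin{proposition}\label{prop-long}
There are positive constants $\mu_0,\eta_0,C_2,C$, independent of $z$, with the following property. Let $0<|\mu|\le\mu_0$ and $0\le\arg\mu\le\pi/8$. Assume that $z\le z_0$ or $\Im\mu\ge C_2|\mu|^2$. Then $R_\mu[U_z]$ has an eigenvalue above the line $\Im c=\eta_0|\mu|^2$, and its resolvent is bounded by $|\mu|^{-C}$ on this line.
\end{proposition}

In particular, $1-\Phi/\Phi(0)$ is an unstable profile.

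\begin{proof}
We drop the index $z$, set $\ell_\mu=\log(1/|\mu|)$, and assume $\Im c\ge|\mu|^3$. For a bounded function $\psi$, let $\cP\psi=J_\mu(U'\psi)$, so that $|\cP\psi|\le S\|\psi\|_{L^\infty}$. Let
$$
\cB\psi=\psi+2\Big(\frac{\cP\psi}{U'}\Big)'=-\psi+2\mu\frac{\cP\psi}{U'}-2\frac{U''\cP\psi}{U'^2}.
$$
By \eqref{Sz}, $\cB$ is bounded on $L^\infty$.

\emph{Reduction to a scalar equation.} Let $\zeta_f=f/(U-c)$. The equation $(R_\mu-c)\zeta=f$ reads $\zeta=\zeta_f+U'm$, where $(U-c)m=\psi-2\mu\cP\psi/U'$ and $\psi=I_\mu\zeta$. Differentiating the relation which defines $m$, and evaluating it at $y=0$, we get the equivalent system
\begin{equation}\label{sys}
(U-c)m'=\zeta_f-\mu\cB\psi,\qquad\psi=I_\mu(\zeta_f+U'm),\qquad c\,m(0)=\frac{2\mu\cP\psi(0)}{U'(0)}.
\end{equation}
Let $\|m'\|_*=\int S|m'|\,dy$. We have
$$
\|I_\mu(U'm)\|_{L^\infty}\le|m(0)|+\|m'\|_*,\qquad\int_0^\infty\frac{S\,dy}{|U-c|}\le C\int_0^1\frac{du}{|u-c|}\le C\ell_\mu .
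$$
As $|\mu|\ell_\mu$ is small, for given $m(0)$ the first two equations in \eqref{sys} have a unique solution, and
$$
\|m'\|_*\le C|\mu|\ell_\mu|m(0)|+|\mu|^{-C}\|f\| .
$$
Let $\cE(c)$ be the right hand side of the third equation when $f=0$ and $m(0)=1$. It is continuous in $c$. The third equation becomes $(c-\cE(c))m(0)=O(|\mu|^{-C}\|f\|)$, the right hand side being a linear form in $f$. When it holds, $|m|\le C|\mu|^{-3}\|\psi\|_{L^\infty}$, so that $\|\zeta\|\le|\mu|^{-C}(|m(0)|+\|f\|)$. It therefore suffices to find a fixed point of $\cE$ above the line, and to prove that $|c-\cE(c)|\ge\eta_0|\mu|^2$ on the line.

\emph{Expansion of $\cE$.} Let $f=0$ and $m(0)=1$. Then $\psi=U+O(|\mu|(\ell_\mu+y))$. Using $\int_y^\infty S\le CS(y)$, we deduce
$$
\cB\psi=b_0+O(|\mu|(\ell_\mu+y)),\qquad b_0=-U-(1-U^2)U''/U'^2 .
$$
Expanding the exponential, we also have, for some bounded real number $b_1$,
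\begin{align*}
2\cP\psi(0)&=2\iint_{s<y}e^{-\mu(2y-s)}U'(y)U'(s)m(s)\,ds\,dy\\
&=1-b_1\mu+\int_0^\infty S^2m'\,dy+O(|\mu|^2\ell_\mu).
\end{align*}
Inserting $m'=-\mu\cB\psi/(U-c)$, we find
\begin{equation}\label{E}
U'(0)\cE(c)=\mu+\mu^2(\cH(c)-b_1)+O(|\mu|^3\ell_\mu^2),\qquad\cH(c)=\int_0^1\frac{\varrho(u)}{u-c}\,du ,
\end{equation}
where $\varrho(U(y))=-S^2b_0/U'$. By \eqref{Sz}, $\varrho$ is real and bounded, and $|\varrho(u)-\varrho(0)|\le Cu$. Also $\varrho(0)=U''(0)/U'(0)^3$. In particular $|\cH|\le C\ell_\mu$ and $|\Im\cH|\le C$.

\emph{Conclusion.} By \eqref{E}, there is $C_3$ such that $\Re\cE\ge|\mu|/C_3$ and $|\cE|\le C_3|\mu|$. Let
$$
\cC=\{c:\ \Re c\ge0,\ \Im c\ge|\mu|^3,\ |c|\le2C_3|\mu|\}.
$$
Again by \eqref{E},
$$
U'(0)\,\Im\cE=\big(1+O(|\mu|\ell_\mu)\big)\Im\mu+\Re(\mu^2)\,\Im\cH+O(|\mu|^3\ell_\mu^2).
$$
If $\Im\mu\ge C_2|\mu|^2$ with $C_2$ large, the first term dominates. If $z\le z_0$, the first term is nonnegative and $\varrho(0)$ is bounded below by a positive constant. So is $\Im\cH$ on $\cC$, because there
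$$
\Im\cH=\varrho(0)\,\Im\int_0^1\frac{du}{u-c}+O(|\mu|\ell_\mu),\qquad\Im\int_0^1\frac{du}{u-c}\ge1 .
$$
In both cases $\Im\cE\ge2\eta_0|\mu|^2$ on $\cC$, for some $\eta_0>0$. Thus $\cE$ maps the convex compact set $\cC$ into itself. Brouwer's theorem gives a fixed point, which lies above the line. On the line, $|c-\cE(c)|\ge\eta_0|\mu|^2$ if $c\in\cC$, and $|c-\cE(c)|\ge|\mu|/C_3$ otherwise.
\end{proof}

\subsection{Growth at a complex wave number}

Let $\alpha_*=\mu_0/2$ and $[\alpha_-,\alpha_+]=[\alpha_*/2,3\alpha_*/2]$. In \eqref{mode} we now regard $k$ and $\alpha$ as independent parameters, with $\alpha$ in the complex disc $|\alpha-\alpha_*|\le\alpha_*/2$. Hardy's inequality gives
$$
\|K\|\le C\|YU'\|_{L^\infty}\le Cg(t)\le Ct^{-1/4}.
$$
As $U$ is real, there is $C_4$, independent of $y_0$, such that
\begin{equation}\label{upper}
\|\zeta(1)\|\le e^{C_4k}\|\zeta(0)\| .
\end{equation}
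There is also $c_0>0$, independent of $y_0$, such that $\eta_0\alpha_*^2\int_{1/2}^1g\delta^2\,dt\ge2c_0$.

We fix $\vartheta\in(0,1/4]$ such that $6C_4\vartheta\le c_0/2$, and set $\alpha^\sharp=\alpha_*(1+i\vartheta)$. We always have $\delta\le1$, and $\delta\le y_0/z_0$ when $z\ge z_0$. We now fix $y_0$ so small that $\mu=\alpha^\sharp\delta(t)$ satisfies the assumptions of Proposition \ref{prop-long} for all $t\in(0,1]$. From now on constants may depend on $y_0$. Then $\delta(t)$ is comparable to $t$, and $g(t)$ to $e^{-y_0^2/4t}$.

\begin{proposition}\label{prop-adj}
There is $f_1\in C_c^\infty(0,\infty)$ such that, for large $k$, the solution of \eqref{adj} with $\alpha=\alpha^\sharp$ and $f(1)=f_1$ satisfies
$$
\|f(0)\|\ge e^{3c_0k/2},\qquad\sup_{t\le1}\|f(t)\|\le e^{Ck^{1/40}}\|f(0)\| .
$$
\end{proposition}

\begin{proof}
By Proposition \ref{prop-long} and \eqref{Sz}, Proposition \ref{prop-Q} applies to $R^\top_{\alpha^\sharp}/g(t)$, with $\eta=\eta_0|\alpha^\sharp|^2\delta^2$ and $\kappa=(C/t)^C$. Let $q_t$ be the resulting form, choose $f_1$ with $q_1(f_1)>0$, and write $q=q_t(f(t))$. Then
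$$
-\dot q\ge2kg\eta\,q+\|f'\|^2+\big(kg\eta/2-2\kappa^C\big)\|f\|^2 .
$$
Define $t_k$ by $ke^{-y_0^2/4t_k}=k^{1/100}$. For $t\ge t_k$, we have $kg\ge ck^{1/100}$, whereas $\kappa$ and $1/\eta$ are bounded by powers of $\log k$. Hence $-\dot q\ge2kg\eta q+\|f\|_{H^1}^2$ on $[t_k,1]$, and therefore
\begin{equation}\label{tk}
ce^{4c_0k}+\int_{t_k}^1\|f\|_{H^1}^2\,dt\le2q(t_k)\le(\log k)^C\|f(t_k)\|^2 .
\end{equation}

For $t\le t_k+t_k^2$ we have $\|kR^\top\|\le Ck^{1/100}$, and thus $-\frac d{dt}\|f'\|^2\le Ck^{1/50}\|f\|^2$. We integrate from $t_k$ to $t$, average over $t\in[t_k,t_k+t_k^2]$, and use \eqref{tk}. The quotient $\mathcal N=\|f'\|^2/\|f\|^2$ then satisfies $\mathcal N(t_k)\le k^{1/40}$.

On $[0,t_k]$ we use the classical argument for backward uniqueness \cite{AN}:
$$
-\tfrac12\dot{\mathcal N}\|f\|^2=-\|f''+\mathcal Nf\|^2+\Re\langle ikR^\top f,f''+\mathcal Nf\rangle\le\tfrac14\|kR^\top f\|^2 .
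$$
It gives $\mathcal N\le Ck^{1/40}$ on this interval. As $|\frac d{dt}\log\|f\||\le\mathcal N+\|kR^\top\|$, the norms $\|f(t)\|$ for $t\le t_k$ agree up to a factor $e^{Ck^{1/40}}$. For $t\ge t_k$ we have $\|f(t)\|^2\le\|f_1\|^2+Ck\int_{t_k}^1\|f\|^2dt$. Both assertions now follow from \eqref{tk}.
\end{proof}

\subsection{End of proof}

We now prove Theorem \ref{theo3}. Let $f_0=f(0)$ be given by Proposition \ref{prop-adj}, and let $\varphi=\alpha^\sharp f_0-f_0'$, so that $f_0=J_{\alpha^\sharp}\varphi$. Since $U'$ decays, $e^{\beta Y}(R^\top-U)$ is bounded on $L^2$. Hence $-\frac d{dt}\|e^{\beta Y}f\|\le\beta^2\|e^{\beta Y}f\|+Ck\|f\|$. Together with \eqref{smooth} and Proposition \ref{prop-adj}, this gives
\begin{equation}\label{loc}
\|\varphi\|_{C^{1/4}}+\|e^{\beta Y}f_0\|\le e^{k^{1/30}}\|f_0\| .
\end{equation}
It follows that $|\varphi(Y_*)|\ge\|f_0\|/k$ for some $Y_*\le k^{1/10}$. Otherwise the formula $f_0=J_{\alpha^\sharp}\varphi$ would give $|f_0|\le C\|f_0\|/k$ for $Y\le k^{1/10}/2$. By \eqref{loc}, the norm of $f_0$ on the rest of the half line is $o(\|f_0\|)$, and we would have a contradiction.

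In \eqref{psir} we take $r=M^{-2}$ and a single row: $A_l=1$ for one index $l$ such that $|Y_l-Y_*|\le3r$, and $A_l=0$ otherwise. For complex $\alpha$, let $\zeta_\alpha$ solve \eqref{mode} with datum $\psi_r'+\alpha\psi_r$, and set
$$
F(\alpha)=\int_0^\infty\zeta_\alpha(1)f_1\,dY .
$$
This function is holomorphic near the disc $|\alpha-\alpha_*|\le\alpha_*/2$, where $|F|\le e^{2C_4k}$ by \eqref{upper}. By duality, \eqref{Riemann} and \eqref{loc},
$$
|F(\alpha^\sharp)|\ge c\,\Big|\int\psi_r\varphi\,dY\Big|\ge\frac{cr}k\|f_0\|\ge e^{c_0k}.
$$
In the upper half disc, the harmonic measure of the half circle seen from $\alpha^\sharp$ is $\omega=\frac4\pi\arctan(2\vartheta)\le3\vartheta$. Since $\log|F|$ is subharmonic,
$$
c_0k\le(1-\omega)\max_{[\alpha_-,\alpha_+]}\log|F|+6C_4\vartheta k .
$$
By the choice of $\vartheta$, there is a \emph{real} $\alpha_k\in[\alpha_-,\alpha_+]$ such that $|F(\alpha_k)|\ge e^{c_0k/2}$.

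We take $h=\alpha_k/k$ and $\nu_k=h^2$. The corresponding seed \eqref{rows} satisfies $\|v^1(1/h)\|_2\ge e^{c_0k/3}$. Theorem \ref{theo-soft} applies with $\tau_1=1/h$, $\gamma=c_0\alpha_*/12$ and $\Gamma=e^{c_0k/6}$. It gives $\epsilon_k\le e^{-c_0k/6}$ such that $\epsilon_k\phi$ bursts at some time $T_k\le1/h$. By \eqref{close}, assertion (i) holds with $w_k=\epsilon_k\phi$, at the times $hT_k$.

For (ii), we use Lemma \ref{lem-train} with $\ell=e^{Ck}$. If $p$ is large, the $W^{s,p}$ norms of the fields $\epsilon_k\phi^\ell$ are $O(e^{-c_0k/12})$. Lemma \ref{lem-glue}, applied to these fields for $k\ge k_0$, gives the vortex field $w$. For $k_0$ large we have $\|w\|_{L^\infty}\le\sigma$, and \eqref{rem} ends the proof. \qed

\end{document}
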